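\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\Art}{\mathrm{Art}}
\newcommand{\PA}{\mathit{PA}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bb}{\mathbf b}
\newcommand{\sP}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}

\title{Residual finiteness of triangle Artin groups and of Artin groups of hyperbolic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Artin group on three generators is residually finite. More generally, an Artin group is residually finite whenever its Coxeter group is hyperbolic. We also show that every pure Artin group is residually torsion-free nilpotent.
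\end{abstract}
\maketitle

Let $\Art_{MNP}$, with $M\le N\le P$, be the Artin group on three generators whose braid relations have lengths $M$, $N$ and $P$. Following Squier's work on the Euclidean case \cite{Sq}, Jankiewicz split $\Art_{MNP}$ as a graph of free groups when $M>2$ or $N>3$, and deduced residual finiteness under some parity conditions \cite{J1,J2}. We prove residual finiteness with no condition on the labels.

\begin{thmx}\label{A}
Every Artin group on three generators is residually finite.
\end{thmx}

The other triples with $M>2$ or $N>3$ were treated in \cite{J3}, and the triples $(2,3,2n)$ with $n>3$ by Meyer \cite{Me}. Spherical Artin groups are linear \cite{CW,Di}. This left the groups $\Art_{23P}$ with $P\ge7$ odd. Wu and Ye proved that they do not split as graphs of free groups \cite{WY}, so the earlier method does not apply to them.\footnote{A remark in \cite{RK} states that triangle Artin groups with pairwise coprime labels are not residually finite, citing \cite{WY} for simplicity of the commutator subgroup. What \cite{WY} proves is that this subgroup is perfect, which is compatible with Theorem~\ref{A}.} Our argument uses no splitting, and it works in every rank and dimension.

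\begin{thmx}\label{B}
If the Coxeter group of an Artin group $A$ is Gromov-hyperbolic, then $A$ is residually finite.
\end{thmx}

By Moussong's criterion \cite{Da}, the hypothesis excludes only irreducible affine standard parabolic subgroups of rank at least $3$ and pairs of commuting infinite standard parabolic subgroups. For instance, Theorem~\ref{B} covers all Artin groups with labels $\ge4$, and all those with labels $\ge3$ and no $(3,3,3)$ triangle. Beyond rank three, residual finiteness was known for spherical groups, for several even families \cite{BMP,JS}, and for certain $2$-dimensional groups \cite{J1,Go}.

We do not settle whether all Artin groups are residually finite. Half of our proof does hold in that generality. The \emph{pure} Artin group is the kernel of the map onto the Coxeter group.

\begin{thmx}\label{C}
Every pure Artin group is residually torsion-free nilpotent. In particular, it is residually finite and bi-orderable.
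\end{thmx}

This is due to Falk and Randell for pure braid groups \cite{FR} and to Marin in spherical type \cite{Mar}.

The proofs rely on a theorem from a recent preprint of OpenAI \cite{OAI}, which says that an Artin group acts faithfully on a category of complexes (Theorem~\ref{oai}). That action does not itself provide finite quotients. We transfer its faithfulness to an action on a polynomial ring, the classical limit of the action of Kashiwara, Kim, Oh and Park \cite{KKOP2}. The latter has a fixed point, and the jets at that point give nilpotent quotients of the pure Artin group, in the spirit of Bass and Lubotzky \cite{BL}. Each quotient involves only finitely many walls of the Coxeter group. In the hyperbolic case we make these walls periodic by cutting and pasting covering spaces, as in the separability and combination theorems of \cite{Sc,Gi,BC}. This produces finite index subgroups of the Artin group itself.

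\subsection*{Organization}
Section~\ref{sec:bg} collects the results that we quote. In Section~\ref{sec:nil} we prove Theorem~\ref{C} in a stronger form, Theorem~\ref{strong}. In Section~\ref{sec:rf} we deduce Theorems~\ref{B} and~\ref{A}.

\section{Background}\label{sec:bg}

\subsection{Walls and meridians}\label{walls}
Let $(W,S)$ be a Coxeter system with $S$ finite. Let $A$ be its Artin group, with generators $\sigma_s$, and let $\PA=\ker(A\to W)$. Let $V$ be the geometric representation and $\Sigma$ the Davis complex with its CAT(0) metric \cite{Da}. Each reflection has two roots $\pm\alpha\in V$ and a \emph{wall} $H\subset\Sigma$, its fixed set. We also say that $H$ contains $y\in V^*$ if $y(\alpha)=0$.

Walls form a locally finite family, and walls and half-spaces are convex. Suppose that a set $\lambda$ of walls has nonempty intersection $X$, and let $\mathbf n\subset V$ be the span of their roots. A wall contains $X$ exactly when its roots lie in $\mathbf n$. A neighbourhood of $X$ is isometric to the product of $X$ with a ball in the Euclidean space $\mathbf n$, and the walls containing $X$ are products there.

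For a set $\cW$ of walls put
\[
M(\cW)=\{(x,y)\in\Sigma\times V^*:\text{no wall of $\cW$ contains both $x$ and $y$}\},
\]
and write $M$ when $\cW$ consists of all walls. The group $W$ acts freely on $M$, with $\pi_1(M/W)=A$ and $\pi_1M=\PA$ \cite{vdL,CD}.

A \emph{meridian} of $H$ is an element $a\sigma_s^2a^{-1}$ such that $a\sigma_sa^{-1}$ maps to the reflection in $H$. Meridians generate $\PA$. Replacing $\Sigma$ by the interior of the Tits cone does not change the homotopy type of $M(\cW)$, and exhibits $M$ as the complement in a manifold $M(\cW)$ of connected submanifolds of codimension two. Hence the meridians of one wall are conjugate in $\PA$, and $\pi_1M(\cW)$ is the quotient of $\PA$ by the meridians of the walls not in $\cW$.

The representation $V$ is defined over a ring of algebraic integers. Let $W_0<W$ be the congruence subgroup modulo $3$. It is normal, torsion-free and of finite index, and none of its elements sends a root to its negative. If $w\in W_0$ preserves a set $\lambda$ as above, then $w$ normalizes, and hence centralizes, the finite group generated by the reflections in $\lambda$. So $w$ fixes $\mathbf n$ pointwise.

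\begin{thm}[Haglund--Wise \cite{HW}]\label{hw}
Quasiconvex subgroups of hyperbolic Coxeter groups are separable.
\end{thm}

\subsection{Zigzag algebras}
Let $\Gamma$ be a finite graph without loops, possibly with multiple edges, and let $I$ be its vertex set. Its root lattice $\Lambda=\bigoplus_{i\in I}\Z\alpha_i$ has the form in which $(\alpha_i,\alpha_i)=2$ and $-(\alpha_i,\alpha_j)$ is the number of edges between $i$ and $j$. Write $s_i$ for the reflection in $\alpha_i$. Let $A_\Gamma$ be the Artin group in which $\sigma_i,\sigma_j$ have label $2$, $3$ or $\infty$ according as they are joined by no edge, one edge or more.

The \emph{zigzag algebra} $Z$ is the quotient of the path algebra of the doubled graph in which all paths of length two that backtrack along an edge at a given vertex are equal, and all other paths of length at least two vanish. Let $P_i=Z1_i$ be its indecomposable projectives, and let $\mathcal K$ be the homotopy category of bounded complexes of finitely generated graded projectives. The twists
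\[
B_iX=\operatorname{Cone}(P_i\otimes 1_iX\to X)
\]
define an action of $A_\Gamma$ on $\mathcal K$ \cite{HK,HL}.

\begin{thm}[OpenAI \cite{OAI}]\label{oai}
For every $(W,S)$ there are a bipartite graph $\Gamma$ and disjoint nonempty sets $I_s\subset I$, $s\in S$, each spanning no edge, with the following properties.
\begin{enumerate}
\item The map $\sigma_s\mapsto\prod_{i\in I_s}\sigma_i$ defines a homomorphism $A\to A_\Gamma$. Thus $A$ acts on $\mathcal K$ and $W$ acts on $\Lambda$.
\item There is a $W$-equivariant linear map from the span of $\{\alpha_i:i\in\bigcup I_s\}$ to $V$ that sends $\alpha_i$, for $i\in I_s$, to a positive multiple of the simple root of $s$.
\item For every $a\neq1$ in $A$ there is $j\notin\bigcup I_s$ with $aP_j\not\simeq P_j$.
\end{enumerate}
\end{thm}

Here is the dictionary with \cite{OAI}, where we take $X=\emptyset$. The graph is that of the unfolded vertices in \cite[\S2]{OAI}. Choosing dual bases of arrows for the symmetric trace identifies the algebra there with $Z$. Part (1) follows from the lemma on finite unfoldings, and (2) is the transpose of the relation $\widetilde C\phi=\phi C$. Part (3) is the equality $H(S,1)=A_X$ of \cite[\S1.2]{OAI}.

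That graph need not be bipartite, so we have replaced it by its bipartite double cover and each $I_s$ by its preimage. This preserves (2). It preserves (1) because $I_s\cup I_t$ spans a forest when $m_{st}<\infty$. It preserves (3) because pushing complexes down from the cover commutes with the action of $A$.

\subsection{Crystals}\label{crystals}
Let $\mathfrak n$ be the maximal nilpotent subalgebra of the Kac--Moody algebra of $\Gamma$, and let $\mathfrak B=B(\infty)$ be its crystal. It has a highest element $1$, operators $e_i,f_i,e_i^*,f_i^*$ and functions $\eps_i,\eps_i^*$. Write $\dim b\in\Lambda$ for minus the weight of $b$.

Saito's reflection \cite{Sa} is a bijection $\theta_i:\{\eps_i=0\}\to\{\eps_i^*=0\}$. The element $\theta_ib$ is the one of the form $f_i^k(e_i^*)^{\max}b$ with dimension $s_i(\dim b)$. On sequences $\bb=(b_m)_{m\in\Z}$ with almost all $b_m=1$, Park \cite{Pa} defines bijections
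\[
(R_i\bb)_m=(f_i^*)^{\eps_i(b_{m-1})}\,\theta_i(e_i^{\max}b_m).
\]
Let $\bb^j$ be the sequence with $b_0=f_j1$ and all other entries $1$.

Kashiwara and Saito \cite{KS} identify $\mathfrak B$ with the set of irreducible components of the varieties of nilpotent modules over the preprojective algebra $\Pi$ of $\Gamma$. Call a module $N$ \emph{generic} if its orbit is dense in a component, and denote that component by $b(N)$. If $\operatorname{Ext}^1_\Pi(N,N)=0$, then $N$ is generic, by the dimension formula of \cite{CB}.

The \emph{$i$-top} of $N$ is its largest quotient that is a sum of copies of the simple module $S_i$. The \emph{$i$-socle} is its largest such submodule. Let $N'$ be the kernel of the map to the $i$-top, and $N''$ the quotient by the $i$-socle. By \cite{KS}, if $N$ is generic then so are $N'$ and $N''$, and
\begin{equation}\label{ks}
b(N')=e_i^{\max}b(N),\qquad b(N'')=(e_i^*)^{\max}b(N).
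\end{equation}

\subsection{Bosonic extensions}
Let $G(b)$, $b\in\mathfrak B$, be the dual canonical basis of the quantum coordinate ring $A_q(\mathfrak n)$. Put $u_i=G(f_i1)$ and $u_i^{[n]}=q^{n(n-1)/2}u_i^n$. Then \cite{Ki1,Ki2}
\begin{equation}\label{tri}
\begin{aligned}
u_i^{[n]}G(b)&\in G(f_i^nb)+\textstyle\sum_{\eps_i(b')<n}q\Z[q]\,G(b')&&\text{if }\eps_i(b)=0,\\
G(b)u_i^{[n]}&\in G(f_i^{*n}b)+\textstyle\sum_{\eps_i^*(b')<n}q\Z[q]\,G(b')&&\text{if }\eps_i^*(b)=0.
\end{aligned}
\end{equation}
The \emph{bosonic extension} $\widehat{\mathcal A}$ is generated by copies of $A_q(\mathfrak n)$ indexed by $m\in\Z$. We write $x_m$ for $x$ in the $m$-th copy, and give $G(b)_m$ the weight $(-1)^m\dim b$. The relations between the copies are
\begin{equation}\label{boson}
u_{i,m}u_{j,p}=q^{-(\wt u_{i,m},\wt u_{j,p})}u_{j,p}u_{i,m}+\delta_{ij}\delta_{p,m+1}(q-q^3)\qquad(m<p).
\end{equation}
The generators in \cite{KKOP1,KKOP2} are $q^{-1/2}u_{i,m}$.

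\begin{thm}[Kashiwara--Kim--Oh--Park \cite{KKOP1,KKOP2}]\label{kkop}\leavevmode
\begin{enumerate}
\item The products $\sP(\bb)=\cdots G(b_1)_1G(b_0)_0G(b_{-1})_{-1}\cdots$ form a basis of $\widehat{\mathcal A}$.
\item There is an involution $c$, semilinear for $q\mapsto q^{-1}$, that fixes every $G(b)_m$ and satisfies $c(xy)=q^{(\wt x,\wt y)}c(y)c(x)$.
\item The group $A_\Gamma$ acts on $\widehat{\mathcal A}$ by algebra automorphisms $a\mapsto T_a$. The generator $T_i$ reflects weights by $s_i$, and
\[
T_iu_{i,m}=u_{i,m+1},\qquad T_iG(b)_m=G(\theta_ib)_m\quad\text{if }\eps_i(b)=0.
\]
\end{enumerate}
\end{thm}

By \cite{Lu}, the map $G(b)\mapsto G(\theta_ib)$ is the inverse transpose of Lusztig's braid symmetry between the two corresponding subalgebras of $U_q(\mathfrak n)$.

\section{Nilpotent quotients}\label{sec:nil}

In this section $(W,S)$ is arbitrary and $\Gamma$ is given by Theorem~\ref{oai}. Our goal is the following.

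\begin{thm}\label{strong}
For every $g\ne1$ in $\PA$ there is a homomorphism from $\PA$ onto a finitely generated torsion-free nilpotent group that does not kill $g$, and that kills the meridians of all but finitely many walls.
\end{thm}

\subsection{From complexes to the crystal}
The linear complexes form the heart of a bounded $t$-structure on $\mathcal K$ \cite{MOS,HL}. Since $\Gamma$ is bipartite, the equation $d^2=0$ for a linear complex is the preprojective relation. So the heart is the category of finite-dimensional graded $\Pi$-modules, with $P_i$ corresponding to $S_i$. Write $H^m$ for cohomology in this $t$-structure and $(k)$ for the grading shift of the heart. Put
\[
E^n(X,Y)=\bigoplus_k\operatorname{Hom}_{\mathcal K}(X,Y(k)[n]).
\]
Then $E^n(P_i,P_j)$ is the degree $n$ part of $1_iZ1_j$. Hence, on the heart, $E^n$ vanishes unless $0\le n\le2$, and its Euler characteristic is the form $(\ ,\ )$. On the heart we also have $E^0=\operatorname{Hom}_\Pi$ and $E^1=\operatorname{Ext}^1_\Pi$. The trace of $Z$ gives $E^n(X,Y)\cong E^{2-n}(Y,X)^*$. From now on we suppress the shifts $(k)$.

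The first step of the next proof follows Ishii and Uehara \cite{IU}. The comparison with Saito's reflection is as in Baumann and Kamnitzer \cite{BK}.

\begin{lem}\label{layers}
Let $X=aP_j$ with $a\in A_\Gamma$. Every $H^mX$ is generic, and the sequence $\bb(X)=(b(H^mX))_m$ satisfies $\bb(B_iX)=R_i\bb(X)$.
\end{lem}

\begin{proof}
The spectral sequence $\bigoplus_mE^p(H^mX,H^{m+r}X)\Rightarrow E^{p+r}(X,X)$ is concentrated in the columns $p=0,1,2$, so the middle column survives. As $E^1(X,X)=E^1(P_j,P_j)=0$, every $H^mX$ has no self-extensions and is generic. The same holds for $B_iX$.

We have $B_iS_i=S_i[-1]$. Suppose that a module $K$ has zero $i$-top, so that $E^2(S_i,K)=0$. The triangle defining $B_iK$ shows that $B_iK$ is a module, and gives an exact sequence
\begin{equation}\label{refl}
0\to K''\to B_iK\to E^1(S_i,K)\otimes S_i\to0.
\end{equation}
The dimension vector of $B_iK$ is $s_i(\dim K)$. Its $i$-socle is zero, because $E^0(S_i,B_iK)=E^{-1}(S_i,K)=0$. Since $K''$ has zero $i$-top, \eqref{refl} shows that $(B_iK)'=K''$. If $K$ and $B_iK$ are both generic, then \eqref{ks} gives $b(B_iK)=\theta_ib(K)$.

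For any module $N$, the submodule $N'$ has zero $i$-top, since $S_i$ has no self-extensions. Hence $B_iN$ has only two cohomology modules: $H^0$ is $B_i(N')$, and $H^1$ is the $i$-top of $N$. Write $\bb(X)=(b_m)$ and $K=(H^mX)'$. Applying $B_i$ to the truncation triangles of $X$ gives
\[
0\to S_i^{\,\eps_i(b_{m-1})}\to H^m(B_iX)\to B_iK\to0.
\]
The first term is the $i$-socle of the second, because $B_iK$ has zero $i$-socle. So $B_iK$ is generic, and by \eqref{ks}
\[
b(H^m(B_iX))=(f_i^*)^{\eps_i(b_{m-1})}b(B_iK)=(f_i^*)^{\eps_i(b_{m-1})}\theta_i(e_i^{\max}b_m).\qedhere
\]
\end{proof}

\begin{cor}\label{moves}
For every $a\ne1$ in $A$ there is $j$ with $\bb(aP_j)\neq\bb^j$.
\end{cor}

\begin{proof}
Take $j$ from Theorem~\ref{oai}(3). If $\bb(aP_j)=\bb^j$, then $aP_j\simeq P_j(k)$ for some $k$. The twists $B_i$ with $i\ne j$ do not change the coefficient of $P_j$ in the graded Grothendieck group. So $k=0$, a contradiction.
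\end{proof}

\subsection{From the crystal to a polynomial ring}
Let $\cL$ be the $\Z[q]$-span of the $\sP(\bb)$. The \emph{height} of $\sP(\bb)$ is the sum of the heights of the vectors $\dim b_m$. The next lemma is in line with the compatibility of $T_i$ with global bases in \cite{KKOP2}. We give a direct proof of what we need. Faithfulness of the action on $\widehat{\mathcal A}$ is studied in \cite{KKOP3}, but for us it is essential that the leading term survives at $q=1$.

\begin{lem}\label{top}
Let $a\in A_\Gamma$. Then $T_a\cL=\cL$, and $T_au_{j,0}$ is the sum of $\sP(\bb(aP_j))$ and terms of smaller height.
\end{lem}

\begin{proof}
Given $\bb$, put $n_m=\eps_i(b_m)$ and $b'_m=e_i^{\max}b_m$. With products taken in decreasing order of $m$, Theorem~\ref{kkop}(3) gives
\begin{equation}\label{regroup}
T_i\prod_m\bigl(u_i^{[n_m]}G(b_m')\bigr)_m=\prod_m\bigl(G(\theta_ib'_m)\,u_i^{[n_{m-1}]}\bigr)_m.
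\end{equation}
By \eqref{tri}, the products on each side run through a basis of $\cL$ as $\bb$ varies. Modulo $q\cL$ they are $\sP(\bb)$ and $\sP(R_i\bb)$ respectively. So $T_i$ preserves $\cL$ and induces $R_i$ on $\cL/q\cL$. By Lemma~\ref{layers}, the element $x=T_au_{j,0}$ lies in $\sP(\bb(aP_j))+q\cL$.

Each $T_i$ preserves the form on weights and sends the generators $u_{j,m}$ to elements fixed by $c$. Hence $T_i$ commutes with $c$, and $c(x)=x$. By \eqref{boson}, $c$ fixes each $\sP(\bb)$ modulo terms of smaller height. Therefore the coefficient of any term of maximal height in $x$ is a polynomial invariant under $q\mapsto q^{-1}$. It is thus constant, equal to its value at $q=0$. The only such term is $\sP(\bb(aP_j))$, with coefficient $1$.
\end{proof}

Now set $q=1$ and extend scalars to $\Q$. The integral form of $A_q(\mathfrak n)$ becomes the graded dual $C$ of $U(\mathfrak n)$. This is a commutative polynomial ring on homogeneous generators, finitely many of each weight. The lattice $\cL$ becomes the vector space
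\[
\cO=\bigotimes_{m\in\Z}C_m,
\]
which we regard as a commutative $\Lambda$-graded ring. Let $\fm\subset\cO$ be the ideal of polynomials without constant term, and let $\tau$ be the shift $x_m\mapsto x_{m+1}$. The maps $T_a$ induce a linear action $a\mapsto t_a$ of $A_\Gamma$ on $\cO$. A \emph{sign} is an automorphism that multiplies the weight space of each $\gamma$ by $\chi(\gamma)$, for some character $\chi:\Lambda\to\{\pm1\}$.

\begin{lem}\label{classical}\leavevmode
\begin{enumerate}
\item Each $t_i$ is a ring automorphism that preserves $\fm$, commutes with $\tau$, and reflects weights by $s_i$.
\item On $\cO/(u_{i,m}:m\in\Z)$, the map $t_i^2$ is a sign. On $\fm/\fm^2$, it is a sign composed with the map that is $\tau^2$ in weights $\pm\alpha_i$ and the identity in all other weights.
\item For every $a\neq1$ in $A$ there is $j$ with $t_au_{j,0}\ne\pm u_{j,0}$.
\end{enumerate}
\end{lem}

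\begin{proof}
Let $C^i$ and $C^{i*}$ be the subalgebras of $C$ spanned by the $G(b)$ with $\eps_i(b)=0$ and with $\eps_i^*(b)=0$. By \eqref{tri}, $C=C^i[u_i]=C^{i*}[u_i]$ is a polynomial ring over each of them. The linear map $\theta_i:C^i\to C^{i*}$ is multiplicative because $T_i$ is. By \eqref{regroup}, $t_i$ is the ring isomorphism that sends $u_{i,m}$ to $u_{i,m+1}$ and acts by $\theta_i$ on each $C^i_m$. This proves (1).

Let $\mathfrak n^i\subset\mathfrak n$ be the sum of the root spaces other than that of $\alpha_i$. Restriction identifies $C/(u_i)$, and so both $C^i$ and $C^{i*}$, with the graded dual of $U(\mathfrak n^i)$. Then $\theta_i$ is the inverse transpose of Lusztig's symmetry at $q=1$. Up to a sign, the latter is the Tits lift of $s_i$, whose square is the sign $\gamma\mapsto(-1)^{(\alpha_i,\gamma)}$. So $t_i^2$ acts on the quotient by a sign, whose character is trivial on $\alpha_i$. In weights other than $\pm\alpha_i$, the space $\fm/\fm^2$ does not change when we divide by the $u_{i,m}$. In weights $\pm\alpha_i$ it is spanned by the $u_{i,m}$. This proves (2).

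Part (3) follows from Corollary~\ref{moves} and Lemma~\ref{top}.
\end{proof}

\subsection{Proof of Theorem~\ref{strong}}
Fix integers $n,r\geq 1$. For a finite set $\Psi\subset\Lambda$, let $J(\Psi)\subset\cO$ be the ideal generated by $\fm^n$, by $(\tau^2-1)^r\fm$, and by the homogeneous elements of $\fm$ whose weight is not in $\Psi$. If $a\in A$ maps to $w\in W$, then $t_aJ(\Psi)=J(w\Psi)$. So $\PA$ acts on $R=\cO/J(\Psi)$. Each weight space of $\fm/\fm^2$ is finitely generated over $\Q[\tau^{\pm2}]$, so $R$ is finite-dimensional.

\smallskip\emph{The action is unipotent up to signs.}
Let $U$ be the group of weight-preserving automorphisms of $R$ that act by a power of $\tau^2$ on each weight space of its cotangent space. The map $\tau^2$ is unipotent there. So $U$ consists of unipotent matrices, and is torsion-free nilpotent. Signs commute with $U$ and have finite order, so together they generate a direct product. By Lemma~\ref{classical}(1) and (2), every meridian acts by an element of this product. Projecting to $U$ gives a homomorphism $\varphi:\PA\to U$.

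\smallskip\emph{Almost all meridians die.}
Consider a meridian $a\sigma_s^2a^{-1}$, where $a$ maps to $w$. Suppose that $\pm w\alpha_i\notin\Psi$ for all $i\in I_s$. Then all $u_{i,m}$ with $i\in I_s$ lie in $J(w^{-1}\Psi)$. By Lemma~\ref{classical}(2), $\sigma_s^2$ acts on $\cO/J(w^{-1}\Psi)$ by a sign. So $\varphi$ kills the meridian. By Theorem~\ref{oai}(2), the vector $w\alpha_i$ determines the wall of $wsw^{-1}$. Hence only finitely many walls have meridians outside $\ker\varphi$. It follows that the nilpotent group $\varphi(\PA)$ has finitely generated abelianization, and so is finitely generated.

\smallskip\emph{The element $g$ survives for suitable $n,r,\Psi$.}
By Lemma~\ref{classical}(3), for some $j$ both polynomials $F_\pm=t_gu_{j,0}\pm u_{j,0}$ are nonzero. Choose homogeneous polynomial generators of $C$. Choose a finite set $\Xi$ of them and integers $d,n$ such that $F_\pm$ are polynomials of degree less than $n$ in the variables $\xi_l$ with $\xi\in\Xi$ and $|l|\le d$. Let $R'$ be the polynomial ring in these variables modulo all monomials of degree $n$. Let $\Psi$ be the finite set of weights that occur in $R'$.

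Let $p_l$ be the polynomial of degree $2d$ with $p_l(m)=\delta_{lm}$ for all integers $|m|\le d$. Define a weight-preserving ring homomorphism $\eta:\cO\to R'$ by
\[
\eta(\xi_m)=\sum_{|l|\le d,\ l\equiv m\ (2)}p_l(m)\,\xi_l\quad\text{for }\xi\in\Xi,\qquad\eta(\xi_m)=0\quad\text{for }\xi\notin\Xi.
\]
Then $\eta(F_\pm)\ne0$. For every $x\in\fm$, the function $k\mapsto\eta(\tau^{2k}x)$ is a polynomial of degree at most $2dn$. So $\eta$ kills $J(\Psi)$ when $r=2dn+1$. Thus $F_\pm\neq0$ in $R$, the element $g$ does not act on $R$ by a sign, and $\varphi(g)\ne1$.\qed

\smallskip
Theorem~\ref{C} follows, since finitely generated torsion-free nilpotent groups are residually finite and bi-orderable.

\section{Residual finiteness}\label{sec:rf}

Until Section~\ref{sec:proofs} we assume that $W$ is hyperbolic, and we fix a finite group $Q$. A \emph{torsor} is a principal $Q$-bundle. We say that a point $(x,y)\in M(\cW)$ lies \emph{over} $x$.

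A \emph{configuration} $(L,\cW,\cT)$ consists of a quasiconvex subgroup $L<W_0$, an $L$-invariant set of walls $\cW$, and an $L$-equivariant torsor $\cT$ on $M(\cW)$. A \emph{flat} is a nonempty intersection of walls of $\cW$, where $\Sigma$ counts as the intersection of no walls. For a flat $X$, let $\lambda_X$ be the set of walls of $\cW$ that contain $X$, and call $|\lambda_X|$ the \emph{multiplicity} of $X$.

The configuration is \emph{$k$-closed} if some closed $L$-invariant set $E\subset\Sigma$, with $E/L$ compact, meets every flat and contains every flat of multiplicity greater than $k$. In a $(-1)$-closed configuration $E=\Sigma$, so $L$ has finite index in $W$.

\begin{prop}\label{close}
Let $(L,\cW,\cT)$ be a $k$-closed configuration with $k\geq0$, and let $D\subset\Sigma$ be a ball. There is a $(k-1)$-closed configuration that has the same walls and the same torsor over $D$.
\end{prop}

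We enlarge $E$ so that it contains $D$. Note that $E$ is quasiconvex. In the next three subsections $X$ denotes a flat of multiplicity $k$. By local finiteness there are finitely many $L$-orbits of these. Let $\pi_X:\Sigma\to X$ be the nearest point projection. Let $G_X$ be the stabilizer of $\lambda_X$ in $W_0$, which acts cocompactly on $X$. Then $L_X=L\cap G_X$ is the stabilizer of $X$ in $L$.

\subsection{The torsor near a flat}
Let $\mathbf n$ be the span of the roots of $\lambda_X$, and let
\[
F=\{(v,y)\in\mathbf n\times\mathbf n^*:\text{no wall of $\lambda_X$ contains both $v$ and $y$}\}.
\]
This is the complement of a complex hyperplane arrangement, so it is connected.

Given $(x,y)\in M(\lambda_X)$, slide $x$ along the geodesic towards $\pi_X(x)$ until it is within a small fixed distance of $X$. This does not change which walls of $\lambda_X$ contain $x$, because walls are convex and have product neighbourhoods. Now take the normal coordinate of $x$, and restrict $y$ to $\mathbf n$. We obtain a map $\nu:M(\lambda_X)\to F$, which is $G_X$-invariant by Section~\ref{walls}. For every open $O\subset X$, the map $(\pi_X,\nu)$ is a homotopy equivalence from the part of $M(\lambda_X)$ over $\pi_X^{-1}(O)$ to $O\times F$.

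\begin{lem}\label{product}
After replacing $L$ by a finite index subgroup, for each $X$ there is a torsor $\mathcal F_X$ on $F$ with the following property. Let $O\subset X$ be open and $L_X$-invariant, and suppose that $\pi_X^{-1}(O)$ meets no wall of $\cW-\lambda_X$. Then over $\pi_X^{-1}(O)$ the torsor $\cT$ is $L_X$-equivariantly isomorphic to $\nu^*\mathcal F_X$.
\end{lem}

\begin{proof}
Let $X^\circ$ be the complement in $X$ of the walls of $\cW-\lambda_X$. Over a small product neighbourhood of a point $x\in X^\circ$, the map $\nu$ is a homotopy equivalence from $M(\cW)$ to $F$. So $\cT$ determines a torsor $\cT_x$ on $F$, which is locally constant in $x$.

We claim that all the $\cT_x$ are isomorphic. Let $x_t$ be a geodesic joining two points of $X^\circ$. It meets finitely many walls of $\cW-\lambda_X$, and their roots are not in $\mathbf n$. Choose $y_0\in V^*$ that vanishes on $\mathbf n$ and on none of these roots, and choose a linear section $\mathbf n^*\to V^*$. For all sufficiently small $(v,y)\in F$, the point $((x_t,v),y_0+y)$ lies in $M(\cW)$ for all $t$. This homotopy proves the claim.

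Let $\mathcal F_X$ be one of the $\cT_x$. The sets $\operatorname{Isom}(\mathcal F_X,\cT_x)$ form an $L_X$-equivariant finite covering space of $X^\circ$ with nonempty fibres. An isomorphism as in the statement is the same as an $L_X$-invariant section over $O$. Each component $K$ of $X^\circ$ is convex, so the covering is trivial over $K$. It suffices to arrange that the stabilizer $L_K$ acts trivially on the finite set of sections over $K$, for all $X$ and $K$. We can then choose a section over one component in each $L_X$-orbit and translate it.

The closure $\bar K$ meets $E$, since either $K=X$ or $\bar K$ meets a flat of larger multiplicity. So there are finitely many $L$-orbits of components. By local finiteness, $L_K$ acts cocompactly on the intersection of $\bar K$ with any closed metric neighbourhood of $E$. Since $\bar K$ is convex and $E$ is quasiconvex, $L_K$ is quasiconvex. So is the kernel $L_K^0$ of its action on the sections. By Theorem~\ref{hw}, there is a finite index normal subgroup $W'<W$ with $W'\cap L_K\subset L_K^0$ for one, and hence every, component in each orbit. Replace $L$ by $L\cap W'$.
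\end{proof}

\subsection{The ends of the flats}
Define the \emph{level} of $z\in\Sigma$ by $\ell_X(z)=d(\pi_X(z),E)$. This function is $1$-Lipschitz and $L_X$-invariant.

\begin{lem}\label{ends}
For all large $\rho$, the sets $\Omega_X=\{\ell_X>\rho\}$ are pairwise disjoint. Moreover, $\Omega_X$ is disjoint from $E$ and from every wall of $\cW-\lambda_X$.
\end{lem}

\begin{proof}
In this proof ``near'' means within a distance that depends only on $\Sigma$, $E$ and the configuration. Choose $e\in E\cap X$. By hyperbolicity, the geodesic $[z,e]$ passes near $\pi_X(z)$ and then follows $[\pi_X(z),e]$. If $z\in E$, it follows that $\pi_X(z)$ is near $E$.

Next let $z$ lie in a wall $H\in\cW-\lambda_X$, and choose $e'\in E\cap H$. The side $[e,e']$ of the triangle $zee'$ is near $E$. So $[\pi_X(z),e]$ stays near $[z,e']\subset H$ for a time at least $\ell_X(z)$ minus a constant.

Suppose that $\ell_{X_n}(z_n)\to\infty$ for a sequence of such triples $(X_n,H_n,z_n)$. Move the points $\pi_{X_n}(z_n)$ into a compact set by elements $w_n\in W$. After passing to a subsequence, $\lambda'=w_n\lambda_{X_n}$ and $H'=w_nH_n$ do not depend on $n$, and $X'=w_nX_n$ contains a ray that stays near $H'$.

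Now translate points far along this ray into a compact set. By the pigeonhole principle, infinitely many elements of $W$ commute with the reflections in $H'$ and in all the walls of $\lambda'$. One of them has infinite order. Its centralizer is finite-by-cyclic, so these reflections generate a finite group, and $X'\cap H'\neq\emptyset$. Thus $\pi_{X_n}(z_n)$ is at bounded distance from $X_n\cap H_n$. This is a flat of multiplicity greater than $k$, so it lies in $E$, a contradiction. Hence $\pi_X(H)$ is near $E$.

Finally let $X\ne X'$ both have multiplicity $k$. Each lies in a wall that does not contain the other, so $\pi_X(X')$ and $\pi_{X'}(X)$ are near $E$. Suppose that $x=\pi_X(z)$ and $x'=\pi_{X'}(z)$ are both far from $E$. The geodesics from $z$ to points of $E\cap X$ and $E\cap X'$ stay near each other until they come near $E$. So both pass near $x$ and near $x'$, say first near $x$. Then $x'$ is near $X$. It is therefore near $\pi_{X'}(X)$, and so near $E$, a contradiction.
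\end{proof}

\subsection{Proof of Proposition~\ref{close}}
Replace $L$ as in Lemma~\ref{product}. Take $\rho$ as in Lemma~\ref{ends}, large compared with the hyperbolicity constant. Choose one $X$ from each $L$-orbit.

\smallskip\emph{Step 1: the new group.}
The group $L_X$ acts cocompactly on $X\cap\{\ell_X\le4\rho\}$. It is quasiconvex, being the intersection of the quasiconvex subgroups $L$ and $G_X$. By Theorem~\ref{hw} and Scott's criterion \cite{Sc}, there is a finite index subgroup $S_X<G_X$ containing $L_X$ such that $(X\cap\{\ell_X\le4\rho\})/L_X$ embeds in $X/S_X$. Since $\pi_X$ is $G_X$-equivariant, $\{\ell_X\le4\rho\}/L_X$ embeds in $\Sigma/S_X$. By Lemma~\ref{ends}, the spaces $\Omega_X/L_X$ embed disjointly in $\Sigma/L$. Put
\[
Y_0=\Sigma/L-\bigcup_X\{\ell_X\ge3\rho\}/L_X,\qquad Y_X=\Sigma/S_X-\{\ell_X\le\rho\}/L_X.
\]
Glue each $Y_X$ to $Y_0$ along the \emph{collar} $\{\rho<\ell_X<3\rho\}/L_X$.

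The resulting space is Hausdorff and maps to $\Sigma/W_0$ by a local homeomorphism. Since levels are $1$-Lipschitz, every point has a ball of a fixed small radius that lies in one piece and is a full ball of $\Sigma/L$ or $\Sigma/S_X$. So this map is a covering. Let $Y$ be the component containing the image of $D$ in $Y_0$. Then $Y=\Sigma/L^+$ for a subgroup $L^+<W_0$, which we choose so that the quotient map on $D$ is unchanged.

\smallskip\emph{Step 2: the new walls and torsor.}
Mark the walls of $\cW$ in $Y_0$ and the walls of $\lambda_X$ in $Y_X$. By Lemma~\ref{ends} the markings agree on the collars. Lift them to $\Sigma$. Being marked is a locally constant condition along a wall, and walls are connected. So the marked walls form an $L^+$-invariant set $\cW^+$.

Over $Y_0$ use the torsor $\cT$, and over $Y_X$ use $\nu^*\mathcal F_X$, which is $S_X$-equivariant. Lemma~\ref{product} identifies the two over each collar. They glue to a torsor on $M(\cW^+)/L^+$. Let $\cT^+$ be its lift to $M(\cW^+)$. Nothing has changed over $D$.

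\smallskip\emph{Step 3: $L^+$ is quasiconvex.}
Fix a point $o\in D$, and let $\gamma$ be the image in $Y$ of a geodesic between two points of $L^+o$. A subpath of $\gamma$ that crosses a collar from one side to the other lifts to a geodesic whose endpoints project to points of $X$ at least $2\rho$ apart. By hyperbolicity, it contains a point of the open collar within a uniform distance $\delta$ of $X$. This point is within $3\rho+\delta$ of $E$. Cut $\gamma$ at one such point in each crossing.

Each resulting segment lies in $Y_0$ or in a single $Y_X$. In the first case it lifts to a geodesic with both ends within $3\rho+\delta$ of $E$, and so it stays uniformly close to $E$. In the second case it lifts to a geodesic with both ends within $\delta$ of $X$, and so it stays within $\delta$ of $X$. As $E/L$ and $X/S_X$ are compact, all such $\gamma$ lie in one compact subset of $Y$. Hence $L^+$ is quasiconvex.

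\smallskip\emph{Step 4: the new configuration is $(k-1)$-closed.}
Let $E^+\subset\Sigma$ be the preimage of a compact subset of $Y$ that contains the points of $Y_0$ within $3\rho$ of $E/L$, and the points of each $Y_X$ that lie in $X/S_X$.

Consider a flat of $\cW^+$ of multiplicity at least $k$. In $Y_0$ it lies either in $E$, or in a translate of some $X$ at level less than $3\rho$. In $Y_X$ it can only lie in $X$. So it is contained in $E^+$.

Now consider an arbitrary flat of $\cW^+$. If its image meets some $Y_X$, it is there an intersection of walls of $\lambda_X$. Moving along a geodesic to $X$ with $\pi_X$ constant, we stay in the flat and in $Y_X$, and we reach $E^+$. Otherwise its image lies in $Y_0$ and is the image of a flat of $\cW$, which meets $E$. So every flat meets $E^+$.\qed

\subsection{Proof of residual finiteness}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{B}]
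Let $g\neq1$ in $A$. If $g\notin\PA$, it survives in a finite quotient of the finitely generated linear group $W$. So let $g\in\PA$. Finitely generated nilpotent groups are residually finite. By Theorem~\ref{strong} and Section~\ref{walls}, there are therefore a finite set of walls $\cW$, a finite group $Q$, and a torsor $\cT$ on $M(\cW)$ with nontrivial monodromy along a loop in $M$ that represents $g$. Choose a ball $D$ over which this loop lies.

The configuration $(\{1\},\cW,\cT)$ is $|\cW|$-closed, since it has finitely many flats. Applying Proposition~\ref{close} repeatedly, we obtain a $(-1)$-closed configuration $(L,\cW',\cT')$ with the same torsor over $D$. The group $L$ has finite index in $W$. The restriction of $\cT'$ to $M$ descends to a finite cover of $M/L$, and hence gives a finite cover of $M/W$. Our loop has a lift to this cover that does not close up. So $g$ lies outside some finite index subgroup of $A=\pi_1(M/W)$.
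\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Moussong's criterion, a Coxeter group on three generators, with finite or infinite labels, is hyperbolic unless its labels are $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. Theorem~\ref{B} covers the hyperbolic cases. In the three Euclidean cases, Squier's splittings \cite{Sq} show that the Artin group is virtually a split extension of a finitely generated free group by a free group. It is therefore residually finite, as noted in \cite{J2}.
\end{proof}

\subsection{What remains open}
Theorem~\ref{strong} holds for all Artin groups. Hyperbolicity enters only in Proposition~\ref{close}, through Theorem~\ref{hw}, Lemma~\ref{ends} and Step~3. Lemma~\ref{ends} can fail when $W$ contains $\Z^2$, since two disjoint walls may then stay at bounded distance along a ray. Our methods thus leave residual finiteness undecided for general Artin groups whose Coxeter group contains $\Z^2$. They also do not decide whether the groups $\Art_{23P}$ with $P\geq7$ odd are linear or virtually poly-free.

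\end{document}
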